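\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\kk}{\Bbbk}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}
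\newcommand{\jx}{\langle x\rangle}
\newcommand{\BM}{\mathrm{BM}}

\begin{document}
\title{Symplectic cohomology of affine complete intersections via algebraic loops}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The symplectic cohomology of a smooth affine variety is expected to be the semi-infinite homology of its space of formal Laurent loops. We prove this for all smooth affine complete intersections, over any field and with no hypothesis at infinity. The formula involves only the Borel--Moore homology of explicit finite-dimensional varieties. As applications, we show that the symplectic cohomology of these varieties is invariant under Galois conjugation, and we characterize its vanishing in terms of an algebraic cycle.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}
This paper gives an algebro-geometric formula for symplectic cohomology. Let $f=(f_1,\dots,f_p):\C^N\to\C^p$ be a polynomial map whose differential is surjective along $U=f^{-1}(0)\neq\emptyset$, and suppose that $n=N-p\geq1$. We call $U$ a \emph{smooth affine complete intersection}. It is a Liouville manifold of finite type, so it has a symplectic cohomology $SH^*(U)$, which we grade using the residue volume form.

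Heuristically, $SH^*(U)$ is the homology of the free loop space in ``middle-infinite'' dimension. The idea that Floer theory of an algebraic variety should be computable from \emph{algebraic} loops goes back to Givental \cite{Gi} and Cohen--Jones--Segal \cite{CJS}. In the affine case it takes the following form.

\begin{question}\label{q:main}
Is $SH^*(U)$ the semi-infinite homology of the space $U(\C((t)))$ of formal Laurent loops?
\end{question}

To make this precise, we bound the order of the pole and truncate. For $m\geq0$, set
\begin{equation}\label{eq:Z}
Z(m,j,l)=\Big\{\gamma=\sum_{k=-m}^{l-1}\gamma_kt^k \ \Big|\ \gamma_k\in\C^N,\ \ f(\gamma)\in t^j\,\C[t]^p\Big\}.
\end{equation}
This is an affine variety, in general singular and reducible. For $l\gg j\gg m$, the shifted Borel--Moore homology
\begin{equation}\label{eq:LH}
LH^*_m(U):=H^{\BM}_{2(Nl-pj)-*}\big(Z(m,j,l)\big)
\end{equation}
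is independent of $j$ and $l$ (Lemma~\ref{lem:stable}). The closed embeddings $Z(m,j,l)\subset Z(m+1,j,l)$ make these groups into a directed system. We call its colimit $LH^*(U)$ the \emph{loop homology} of $U$.

\begin{theorem}[see Theorem~\ref{thm:main}]\label{thm:intro}
For every smooth affine complete intersection $U$ and every coefficient field, there is an isomorphism of graded vector spaces
\[ SH^*(U)\cong LH^*(U). \]
It comes from an isomorphism of directed systems, under which $LH^*_m(U)$ corresponds to the Floer cohomology of a Hamiltonian of slope $m+\frac12$.
\end{theorem}

\begin{remark}
The theorem applies to every smooth affine variety whose tangent bundle is algebraically stably trivial (Remark~\ref{rmk:ci}). Examples include smooth affine hypersurfaces, complements of arbitrary hypersurfaces in $\C^n$, and linear algebraic groups. We do not answer Question~\ref{q:main} for other affine varieties. There the statement needs a twist, since $SH^*$ need not even be $\Z$-graded. We also do not claim that our isomorphism is canonical, and we do not discuss products.
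\end{remark}

\subsection{Normal rotation and intersection multiplicity}
The main idea comes from work of C\^ot\'e and Fauteux-Chapleau \cite{CF}. They study a codimension $2$ contact submanifold with trivial normal bundle by means of holomorphic curves in the \emph{ambient} manifold. The dynamics are chosen to preserve the submanifold and to rotate its normal bundle at a prescribed non-resonant rate $r$. The cylinder over the submanifold is then holomorphic, and curves are sorted by their intersection number with it. An inequality between rotation parameters and energy controls the curves which fall into this cylinder.

For $p=1$, the intersection of $U$ with a large sphere is such a submanifold, and $U$ fills it in $\C^N$. We use the same mechanism in the opposite regime: we take the normal rotation so large that the ambient theory sees nothing but $U$. We extend Floer's equation from $U$ to $\C^N$ in such a way that, for each solution $u$ near $U$, the function $w=f\circ u$ satisfies
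\begin{equation}\label{eq:intro-normal}
\partial_sw+i\partial_\theta w+rw=0,\qquad r=j-\tfrac12 .
\end{equation}
Thus $|t|^rw$ is a holomorphic function of $t=e^{s+i\theta}$. If $w$ is bounded on the whole cylinder, then $u$ lies in $U$. If $w$ is bounded as $t\to0$, then this holomorphic function vanishes to order at least $j$, which is the condition on the intersection multiplicity in \eqref{eq:Z}.

When $r$ is large compared to the slope, the Floer trajectories are isolated by a set defined by explicit inequalities on the Fourier modes of $u$ and $w$. These inequalities do not involve the Hamiltonian. We compute the associated Conley index twice: once with Floer's equation (Section~\ref{sec:floer}), and once with the dilations $\gamma(t)\mapsto\gamma(\varrho t)$ of Laurent polynomials (Section~\ref{sec:algebraic}).

\subsection{Applications}
Applying an automorphism $\sigma$ of the field $\C$ to the coefficients of $f$ produces a new variety $U^\sigma$. Conjugate varieties need not be homeomorphic, and $\sigma$ has no evident effect on solutions of Floer's equation.

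\begin{corollary}\label{cor:galois}
For every $\sigma\in\operatorname{Aut}(\C)$ and every coefficient field, $SH^*(U)\cong SH^*(U^\sigma)$.
\end{corollary}

The vanishing of symplectic cohomology, which rules out closed exact Lagrangians, becomes a statement about the cycle of loops without poles.

\begin{corollary}\label{cor:vanishing}
Suppose that $U$ is connected. Then $SH^*(U)=0$ if and only if, for some $m$ and for $l\gg j\gg m$, the fundamental class of $Z(0,j,l)$ vanishes in the Borel--Moore homology of $Z(m,j,l)$.
\end{corollary}

\subsection{Context and related results}
Earlier approaches to the symplectic cohomology of affine varieties start from a normal crossings compactification. Seidel \cite{Se} and McLean \cite{McL1} bounded its growth rate in this way. Ganatra and Pomerleano \cite{GP} constructed a spectral sequence with a topological first page, and proved that it degenerates in the absence of certain holomorphic spheres. Diogo and Lisi \cite{DL} expressed the differential through Gromov--Witten invariants when the divisor at infinity is smooth and monotonicity conditions hold. To our knowledge, no complete algebraic description was available even for general smooth affine hypersurfaces. Theorem~\ref{thm:intro} uses neither a compactification nor curve counts.

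Formal loop spaces were studied by Kapranov and Vasserot \cite{KV}, and Arkhipov and Kapranov \cite{AK} related arc spaces to the quantum cohomology of toric varieties. In the equivariant setting, Gonz\'alez, Mak and Pomerleano \cite{GMP} related Coulomb branch algebras to symplectic cohomology. We also point to Budur's recent preprint on loops and mirror symmetry \cite{Bu}; we do not use it, and we have not compared its definitions with ours.

There is a local analogue of Question~\ref{q:main} for the monodromy of an isolated hypersurface singularity. Following work of McLean \cite{McL2}, Budur, Fern\'andez de Bobadilla, L\^e and Nguyen \cite{BBLN} conjectured that the fixed point Floer cohomology of its iterates is computed by contact loci. See \cite{dBdL} for plane curves and \cite{dLH} for certain semihomogeneous singularities. We do not treat that conjecture here.

Finally, Fourier truncation of the Cauchy--Riemann flow goes back to Conley and Zehnder \cite{CZ}; see also \cite{GIP}. Section~\ref{sec:floer} follows the scheme used by Lidman and Manolescu \cite{LM} in Seiberg--Witten theory. Section~\ref{sec:algebraic} is guided by Robbin and Salamon's description \cite{RS} of the Conley index in terms of the unstable set.

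\subsection{Notation and conventions}
All (co)homology has coefficients in a fixed field $\kk$. Cohomology of compact spaces is \v{C}ech cohomology, so that $\tilde H^*(B/L)=H^*_c(B\setminus L)$ for a compact pair $(B,L)$. The Borel--Moore homology of a variety is dual to $H_c^*$.

We write $\jx=(1+|x|^2)^{1/2}$. Loops are parametrized by $\theta\in\R/2\pi\Z$. The operator $D=-i\partial_\theta$ acts on the $k$-th Fourier mode as multiplication by $k$. The Sobolev norms are $\|u\|_\nu^2=\sum_k(1+|k|)^{2\nu}|u_k|^2$. For $\nu>\frac12$, the space $H^\nu$ is an algebra of continuous functions, and it multiplies $H^{\nu'}$ continuously for $0\leq\nu'\leq\nu$.

\section{Geometric preliminaries}

\subsection{Complete intersections near infinity}
Since $U$ is affine, the surjection of trivial bundles $df|_U$ splits. Hence there are polynomial matrices $G,G_1,\dots,G_p$ with
\begin{equation}\label{eq:G}
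df\cdot G=I+\sum_i f_iG_i .
\end{equation}
Fix an integer $d$ bounding the degrees of $f$, $G$ and the $G_i$. Where $df$ is surjective, let $df^\dagger=df^*(df\,df^*)^{-1}$, and let $P=I-df^\dagger df$ be the orthogonal projection onto $\ker df$.

\begin{lemma}\label{lem:tube}
There are constants $a,C_0\geq1$ and $\kappa\in(0,1]$ with the following properties. On the tube
\[ \cT=\{x\in\C^N \mid C_0\jx^a|f(x)|\leq1\} \]
the map $df$ is surjective, the first derivatives of $P$ and $df^\dagger f$ grow at most polynomially, $df^\dagger f$ is bounded, and $|x-P(x)x|=O(\jx^{1-\kappa})$.
\end{lemma}

\begin{proof}
We first prove the last estimate on $U$. The function
\[ T\mapsto\max\{|x-Px|/|x| : x\in U,\ |x|=T\} \]
is semialgebraic. If it did not tend to zero, curve selection \cite{BCR} would give a curve $x(\tau)=x_0\tau^{-b}+\cdots$ in $U$, with $b>0$ and $x_0\neq0$, along which the ratio stays away from zero as $\tau\to0$. But $x'(\tau)$ is tangent to $U$ and asymptotically parallel to $x(\tau)$, which is a contradiction. A semialgebraic function tending to zero is $O(T^{-\kappa})$ for some $\kappa>0$.

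By \eqref{eq:G}, there is a tube $\cT_0$ of the stated form on which $df$ has a right inverse of norm $O(\jx^d)$. The same bound then holds for $df^\dagger$. Thus $P$ and $df^\dagger f$ have first derivatives of size $O(\jx^q)$ on $\cT_0$, for some $q$. Along the flow of $-df^\dagger f$, the function $f$ decays like $e^{-s}$. If $a$ and $C_0$ are large, the trajectory starting at $x\in\cT$ therefore stays in $\cT_0$, has length $O(\jx^{d-a})$, and converges to some $x'\in U$. For $a\geq d+q+1$, the vectors $x-P(x)x$ and $x'-P(x')x'$ differ by a bounded amount. The lemma follows.
\end{proof}

\begin{remark}\label{rmk:ci}
Let $U\subset\C^N$ be smooth with ideal $\mathcal I$ and stably trivial tangent bundle. After adding coordinates, $\mathcal I/\mathcal I^2$ is free. Lift a basis to $f_1,\dots,f_p\in\mathcal I$. By Nakayama's lemma there is $g\equiv1\bmod\mathcal I$ with $g\mathcal I\subset(f_1,\dots,f_p)$. Then $U\cong\{f=0,\ yg=1\}\subset\C^{N+1}$ is a complete intersection.
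\end{remark}

\subsection{Symplectic cohomology}\label{sub:SH}
Let $\rho=|x|^2/2$ and equip $U$ with the Liouville form $\beta=\frac12\langle ix,\cdot\rangle$. The Liouville vector field is $Z_\beta=\frac12Px$, and
\[ Z_\beta\,\rho=(1-\delta)\rho,\qquad \delta:=|x-Px|^2/|x|^2=O(|x|^{-2\kappa}). \]
For large $R$, let $h_R$ be the function on the end of $U$ which satisfies $Z_\beta h_R=h_R$ and equals $\rho$ on $\{|x|=R\}$. The derivative of $\log(h_R/\rho)$ along $Z_\beta$ is $\delta$, and $|x|$ grows exponentially along the flow. Hence
\begin{equation}\label{eq:compare}
\rho\leq h_R\leq C\rho\quad\text{on }\{|x|\geq R\},
\end{equation}
with $C$ independent of $R$. In particular, $h_R$ is non-increasing in $R$.

We set $X_H=i\nabla H$ and consider orbits of period $2\pi$. Recall that $SH^*(U)$ is the colimit of the groups $HF^*(H)$ over Hamiltonians which, near infinity, satisfy $Z_\beta H=H$ up to a constant and have no periodic orbits \cite{Se,Ab}. We use the following invariance property \cite{UZ}: if a monotone family of such Hamiltonians has no periodic orbit near infinity for any value of the parameter, then its continuation map is an isomorphism.

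After replacing the usual coordinates $(s,\theta)$ by $(-s,-\theta)$, Floer's equation for the complex structure $i$ reads
\begin{equation}\label{eq:floer}
\partial_su=Du+\nabla H(u),
\end{equation}
with the input of the differential at $s=-\infty$.

\begin{lemma}\label{lem:nonres}
Let $c>0$, and let $x$ be a non-zero loop in $U$ with $Dx+c\nabla K(x)=0$. If $|\nabla K-x|\leq\epsilon|x|$ along $x$, then $c\epsilon\geq\operatorname{dist}(c,\Z)$.
\end{lemma}

\begin{proof}
We have $\operatorname{dist}(c,\Z)\|x\|_0\leq\|(D+c)x\|_0\leq c\epsilon\|x\|_0$.
\end{proof}

On $\{|x|=R\}$ we have $\nabla h_R=Px/(1-\delta)=x+o(R)$. So there are numbers $R_0\leq R_1\leq\cdots$ such that $(m+\frac12)h_R$ has no periodic orbit near infinity for $R\geq R_m$. Put
\[ HF^*_m(U):=HF^*\big((m+\tfrac12)h_R\big),\qquad R\geq R_m . \]
Continuation identifies these groups for different $R$, and defines maps $HF^*_m\to HF^*_{m'}$ for $m\leq m'$. By \eqref{eq:compare} our Hamiltonians are cofinal, so that
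\begin{equation}\label{eq:colim}
SH^*(U)=\varinjlim_m HF^*_m(U).
\end{equation}
Lemma~\ref{lem:nonres} also excludes orbits near infinity for all slopes in $(0,\frac12]$. Therefore $HF^*_0(U)=H^*(U)$, and the map to $SH^*(U)$ is the usual unital one.

\begin{construction}\label{con:H}
Fix integers $0\leq m<m'$ and set $c=m+\frac12$, $c'=m'+\frac12$. Choose a smooth function $c(\lambda)$ which equals $c$ for $\lambda\leq\frac14$, equals $c'$ for $\lambda\geq\frac34$, and has positive derivative in between.

Fix a large radius $\bar R$. Write $h=h_{\bar R}$, $\bar\rho=\bar R^2/2$ and $\bar U=U\cap\{|x|\leq\bar R\}$. Let $\psi\geq0$ be a bump function equal to $1$ near $0$, and set
\[ K=\rho-\bar\rho+\psi\big((\rho-\bar\rho)/\epsilon\big)(h-\rho) \]
outside the interior of $\bar U$. Then $K\geq0$. The function $h-\rho$ vanishes on $\partial\bar U$, where its gradient is $\frac{\delta}{1-\delta}Px$. If $\bar R$ is large and then $\epsilon$ is small, it follows that $|\nabla K-x|\leq|x|/(4c')$.

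Now choose $\theta$-dependent Hamiltonians $H_\lambda$ on $U$ which equal $c(\lambda)K$ outside $\bar U$, and which are independent of $\lambda$ for $\lambda\leq\frac14$ and for $\lambda\geq\frac34$. Consider the system
\begin{equation}\label{eq:cont}
\partial_su=Du+\nabla H_\lambda(u),\qquad \partial_s\lambda=\lambda(1-\lambda),\qquad\lambda\in[0,1].
\end{equation}
Its finite-energy solutions are the Floer trajectories of $H_0$ and $H_1$ and the continuation trajectories from $H_0$ to $H_1$. By a generic choice of $H_\lambda$ in the interior of $\bar U$, we arrange that all periodic orbits are non-degenerate and all trajectories are regular \cite{FHS}.
\end{construction}

\begin{lemma}\label{lem:noescape}
All finite-energy solutions of \eqref{eq:cont} lie in $\bar U$. They compute $HF^*_m(U)$, $HF^*_{m'}(U)$ and the map between these groups.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:nonres}, all periodic orbits lie in the interior of $\bar U$. We now use the integrated maximum principle of \cite[Lem.~7.2]{AS}. Return to the usual coordinates, and denote the solution by $v$. The slope $c(s)$ is then non-increasing, and $\xi=dv-X_H\otimes d\theta$ is complex linear.

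Let $\bar\rho+\epsilon$ be a regular value of $\rho\circ v$, with $\epsilon>0$ small, and let $S_\epsilon=\{\rho\circ v\geq\bar\rho+\epsilon\}$. This set is compact. On $S_\epsilon$ we have $\partial_sH\leq0$, and on its boundary we have $\beta(X_H)-H=c(s)\bar\rho$. Hence
\[ \int_{S_\epsilon}|\partial_sv|^2\leq\int_{\partial S_\epsilon}(v^*\beta-H\,d\theta)
=\int_{\partial S_\epsilon}\beta\circ\xi+\bar\rho\int_{S_\epsilon}\partial_sc\;ds\wedge d\theta . \]
The last term is non-positive. If $\mathbf n$ is the outward unit normal, then $\beta(\xi(i\mathbf n))=\frac12d\rho(\xi(\mathbf n))\leq C\epsilon$, because $\partial_{\mathbf n}(\rho\circ v)\leq0$ and $d\rho(X_H)$ vanishes on $\partial\bar U$. By the coarea formula, $\epsilon\cdot\operatorname{length}(\partial S_\epsilon)\to0$ along a sequence $\epsilon\to0$. So $\partial_sv=0$ on the relatively compact open set $\{\rho\circ v>\bar\rho\}$, which is therefore empty.

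The same argument applies if the data on $\bar U$ are instead extended by $c(\lambda)(h-\bar\rho)$ and by an almost complex structure which is cylindrical at infinity. These extended data define the groups and the map in question, and they have the same moduli spaces.
\end{proof}

\subsection{Blocks}
We recall what we need from Conley's theory \cite{Co}.

\begin{definition}
A \emph{block} is a compact subset $B=\{e_i\leq0,\ o_k\leq0\}$ of a Euclidean space, cut out by finitely many smooth functions. We call the sets $B\cap\{e_i=0\}$ \emph{exit faces} and the sets $B\cap\{o_k=0\}$ \emph{entrance faces}. The union of the exit faces is denoted by $L$. A vector field $Y$ is \emph{admissible} if $de_i(Y)>0$ on the $i$-th exit face and $do_k(Y)<0$ on the $k$-th entrance face, for all $i$ and $k$.
\end{definition}

If $Y$ is admissible, then the exit time from $B$ is continuous and $(B,L)$ is an index pair. So $B/L$ represents the Conley index of the maximal invariant subset of $B$.

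\begin{lemma}\label{lem:family}
Let $(B_\tau,L_\tau)$ be a family of blocks over a compact interval $I$, with compact total space $(B_I,L_I)$. Suppose that the defining functions, and some admissible vector fields $Y_\tau$, depend smoothly on $\tau$. Then every inclusion $B_{\tau_0}/L_{\tau_0}\to B_I/L_I$ is a homotopy equivalence.
\end{lemma}

\begin{proof}
Starting from $(\tau,u)\in B_I$, move $\tau$ linearly to $\tau_0$ in unit time, and let $u$ solve $\dot u=TY_\tau(u)$. Send the point to the base point as soon as it meets $L_I$. For $T$ large, all faces are still crossed transversally and in the prescribed directions. We obtain a continuous deformation of $B_I/L_I$ into $B_{\tau_0}/L_{\tau_0}$ which preserves this subspace.
\end{proof}

\begin{theorem}[see \cite{Fl,Mc,Sa}]\label{thm:conley}
Suppose that the maximal invariant set of an admissible vector field consists of finitely many hyperbolic rest points and of orbits connecting them. Suppose that the index, i.e.\ the dimension of the unstable manifold, strictly decreases along every connecting orbit, and that the orbits along which it decreases by one are transverse. Then $\tilde H_*(B/L)$ is the homology of the Morse complex, which is generated by the rest points and whose differential counts these orbits with signs.
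\end{theorem}

\section{Construction of loop homology}

If $\gamma$ has a pole of order at most $m$, then $f(\gamma)\bmod t^j$ depends only on $\gamma\bmod t^{j+dm}$. Hence
\begin{equation}\label{eq:l}
Z(m,j,l+1)=Z(m,j,l)\times\C^N\qquad\text{for }l\geq j+dm .
\end{equation}
The dependence on $j$ is controlled by a version of Hensel's lemma.

\begin{lemma}\label{lem:stable}
For $j>3dm$ and $l>j+dm$, the formula $\Psi_b(\gamma)=\gamma+t^jG(\gamma)b \bmod t^l$ defines an isomorphism
\[ Z(m,j+1,l)\times\C^p\to Z(m,j,l),\qquad(\gamma,b)\mapsto\Psi_b(\gamma). \]
\end{lemma}

\begin{proof}
The $k$-th coefficient of $t^jG(\gamma)b$ involves only coefficients of $\gamma$ of order less than $k$. So $\Psi_b$ is a triangular polynomial automorphism of the space of all $\sum_{k=-m}^{l-1}\gamma_kt^k$, and its inverse is polynomial in $b$. Taylor's formula and \eqref{eq:G} give
\[ f(\Psi_b\gamma)\equiv f(\gamma)+t^jb+t^j\sum_if_i(\gamma)G_i(\gamma)b\pmod{t^{j+1}}, \]
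since the higher terms have order at least $2j-3dm>j$. The last summand has larger order than $f(\gamma)$. Thus $f(\gamma)$ vanishes modulo $t^j$ if and only if $f(\Psi_b\gamma)$ does, and in that case the coefficients of $t^j$ differ by $b$.
\end{proof}

The isomorphisms of \eqref{eq:l} and Lemma~\ref{lem:stable} commute with the inclusions which increase $m$. So \eqref{eq:LH} is a well-defined directed system of finite-dimensional graded vector spaces. The variety $Z(0,j,l)$ is an iterated affine bundle over $U$ of total dimension $Nl-pj$, whence $LH^*_0(U)=H^*(U)$.

\begin{example}
For $U=\C^n$, the group $LH_m^*$ is a copy of $\kk$ in degree $-2nm$, so $LH^*=0$. For $U=\{xy=1\}$, the variety $Z(m,j,l)$ has one component for each value of $\operatorname{ord}_tx\in\{-m,\dots,m\}$. Each is isomorphic to $\C^*\times\C^{2l-j-1}$. Hence $LH^*=\bigoplus_{\Z}H^*(S^1)$, in agreement with $SH^*(T^*S^1)$.
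\end{example}

\section{Normal dynamics and adapted blocks}\label{sec:blocks}

From now on we fix $m<m'$ and the data of Construction~\ref{con:H}. We also fix an integer $j>3dm'$ such that the \emph{rotation parameter} $r=j-\frac12$ satisfies
\begin{equation}\label{eq:r}
r\geq(a+1)\,c' .
\end{equation}

\subsection{Adapted vector fields}
\begin{construction}\label{con:V}
Extend $H_\lambda$ to $\C^N$ so that $\nabla H_\lambda=c(\lambda)x$ outside a compact set, keeping it independent of $\lambda$ for $\lambda\leq\frac14$ and for $\lambda\geq\frac34$. Let $\cT'=\{2C_0\jx^a|f|\leq1\}$. Let $\chi$ be a smooth function of $\jx^{2a}|f|^2$ which equals $1$ on $\cT'$ and is supported in the interior of $\cT$. Define vector fields on $\C^N$, depending on $\theta$ and $\lambda$, by
\[ V_\lambda=\chi\cdot\big(P\nabla H_\lambda-c(\lambda)x-r\,df^\dagger f\big),\qquad W_\lambda=c(\lambda)x+V_\lambda . \]
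\end{construction}

On $U$, the vector field $W_\lambda$ is the gradient of $H_\lambda|_U$. Moreover,
\begin{equation}\label{eq:adapted}
df(W_\lambda)=-rf\qquad\text{on }\cT' .
\end{equation}
Since $f$ is holomorphic, every solution of $\partial_su=Du+W_\lambda(u)$ with values in $\cT'$ gives a solution $w=f(u)$ of $\partial_sw=(D-r)w$. This is \eqref{eq:intro-normal}.

\begin{lemma}\label{lem:small}
There is $\nu\in(\frac12,1)$ such that the supremum of $\|V_\lambda(u)\|_{\nu-1/2}$ over all $\lambda$ and all $\|u\|_\nu\leq3R$ is $o(R)$ as $R\to\infty$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:tube}, $V_\lambda=O(\jx^{1-\kappa})$, and the first derivatives of $V_\lambda$ are $O(\jx^q)$ for some $q$. For any $\nu\in(\frac12,1)$, this gives $\|V_\lambda(u)\|_0=O(R^{1-\kappa})$. The description of $H^\nu$ by difference quotients gives $\|V_\lambda(u)\|_\nu=O(R^{q+1})$. By interpolation,
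\[ \|V_\lambda(u)\|_{\nu-1/2}=O\big(R^{(1-\kappa)(1-\tau)+(q+1)\tau}\big),\qquad\tau=1-\tfrac1{2\nu}. \]
The exponent is less than $1$ when $\nu$ is close to $\frac12$.
\end{proof}

We fix such a $\nu$ and write $\|\cdot\|=\|\cdot\|_\nu$.

\subsection{Blocks of trigonometric polynomials}
Let $E_l$ be the space of loops in $\C^N$ with Fourier modes $-l\leq k<l$, and let $\Pi_l$ be the projection onto $E_l$. On $E_l$ we consider the vector fields
\[ Y_\lambda(u)=(D+c(\lambda))u+\Pi_lV_\lambda(u). \]
We decompose $u=u^-+u^0+u^+$ according to the ranges $k<-m'$, $\ -m'\leq k<-m$ and $k\geq-m$. We decompose $w=f(u)=w^-+w^+$ according to the ranges $k<j$ and $k\geq j$.

\begin{definition}\label{def:blocks}
For $R,\eta,g>0$, let $B(R,\eta,g)\subset E_l$ be the set defined by
\begin{equation}\label{eq:block}
\|u^\pm\|\leq R,\qquad\|u^0\|\leq gR,\qquad\|w^\pm\|\leq\eta .
\end{equation}
The faces corresponding to $u^+$ and $w^+$ are exit faces, and those corresponding to $u^-$ and $w^-$ are entrance faces. We obtain a block \emph{of type $m$} by declaring the $u^0$-face to be an entrance face, and a block \emph{of type $m'$} by declaring it to be an exit face. For $g=1$ we denote the two quotients by $Q=B/L$ and $Q'=B/L'$. Since $L\subset L'$, there is a collapse map $Q\to Q'$.

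Put $M=6(c'+1)$ and $\epsilon_0=1/(8M)$. The \emph{extended block} is
\[ \bB=\big\{(\lambda,u)\ \big|\ -\epsilon_0\leq\lambda\leq1+\epsilon_0,\ \ u\in B(R,\eta,e^{-M|\lambda-1/2|})\big\}. \]
Its faces for $u^\pm$ and $w^\pm$ are labeled as above. The faces $\lambda=1+\epsilon_0$ and $\|u^0\|=Re^{M(\lambda-1/2)}$ are entrance faces. The faces $\lambda=-\epsilon_0$ and $\|u^0\|=Re^{-M(\lambda-1/2)}$ are exit faces. We write $\bQ=\bB/\bL$.
\end{definition}

\begin{proposition}\label{prop:admissible}
There is $R_*$ with the following property. Let $(R,\eta)$ range over a compact subset of $\{R\geq R_*,\ 0<\eta\leq R^{-a-1}\}$. Then for all large $l$:
\begin{enumerate}
\item for $g\in[e^{-M},1]$, the fields $Y_0$ and $Y_1$ are admissible for the blocks $B(R,\eta,g)$ of type $m$ and of type $m'$, respectively;
\item the field $\mathbf Y=\lambda(1-\lambda)\partial_\lambda+Y_\lambda$ is admissible for $\bB$.
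\end{enumerate}
\end{proposition}

\begin{proof}
A loop satisfying \eqref{eq:block} has $|u|\leq CR$ and $|f(u)|\leq CR^{-a-1}$ pointwise. For $R_*$ large, it therefore takes values in $\cT'$.

\emph{The faces $\|u^\pm\|=R$.} On the modes of $u^\pm$ we have $\pm(k+c(\lambda))\geq\kappa_0(1+|k|)$, for some $\kappa_0>0$ independent of $l$ and $\lambda$. Hence
\[ \pm\frac12\frac{d}{ds}\|u^\pm\|^2\geq\|u^\pm\|_{\nu+1/2}\Big(\kappa_0\|u^\pm\|_{\nu+1/2}-\|V_\lambda(u)\|_{\nu-1/2}\Big). \]
This is positive for $R_*$ large, by Lemma~\ref{lem:small}.

\emph{The faces $\|w^\pm\|=\eta$.} By \eqref{eq:adapted},
\[ \partial_sw=(D-r)w-df(u)(1-\Pi_l)V_\lambda(u). \]
Both $df(u)$ and $V_\lambda(u)$ are bounded in $H^\nu$ in terms of $R$ alone. So the last term is $O(l^{-1/2})$ in $H^{\nu-1/2}$. On the modes of $w^\pm$ we have $\pm(k-r)\geq\kappa_1(1+|k|)$ for some $\kappa_1>0$. The previous computation now gives $\pm\frac{d}{ds}\|w^\pm\|^2>0$ for large $l$.

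\emph{The remaining faces.} The component $u^0$ involves a fixed finite set of modes, and $\|u^0\|\geq e^{-M}R$ on the faces in question. For $R_*$ large, Lemma~\ref{lem:small} shows that $\frac d{ds}\log\|u^0\|$ is less than $-\frac14$ when $\lambda\leq\frac14$, greater than $\frac14$ when $\lambda\geq\frac34$, and always at most $c'+1$ in absolute value. This proves (1).

For (2), we need $\frac d{ds}\log\|u^0\|<M\lambda(1-\lambda)$ when $\lambda\leq\frac12$, and $\frac d{ds}\log\|u^0\|>-M\lambda(1-\lambda)$ when $\lambda\geq\frac12$. Both hold, because $M\lambda(1-\lambda)$ is at least $-\frac14$ on $[-\epsilon_0,1+\epsilon_0]$ and exceeds $c'+1$ on $[\frac14,\frac34]$. Finally, $\lambda$ is decreasing at both ends of its range.
\end{proof}

\begin{corollary}\label{cor:cone}
In the situation of Proposition~\ref{prop:admissible}, there is a long exact sequence
\[ \cdots\to\tilde H^*(\bQ)\to\tilde H^*(Q')\to\tilde H^*(Q)\to\tilde H^{*+1}(\bQ)\to\cdots \]
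in which the second map is induced by the collapse.
\end{corollary}

\begin{proof}
View $\bB\cap\{\lambda\leq\frac12\}$ as a family of blocks of type $m$, and $\bB\cap\{\lambda\geq\frac12\}$ as a family of blocks of type $m'$. Let $\bQ^-$ and $\bQ^+$ be the quotients of the total spaces by the fiberwise exit sets. Let $\bQ^0$ be obtained from $\bQ^-$ by collapsing the slice $\lambda=-\epsilon_0$. By Lemma~\ref{lem:family}, the space $\bQ^0$ is acyclic, and $Q'\to\bQ^+$ is a homotopy equivalence. The space $\bQ$ is obtained by attaching $\bQ^0$ to $\bQ^+$ along the slice $Q\subset\bQ^0$ at $\lambda=\frac12$, using the collapse map. The claim is the resulting Mayer--Vietoris sequence.
\end{proof}

\section{Floer trajectories and the Conley index}\label{sec:floer}

The finite-energy solutions of \eqref{eq:cont} lie in $\bar U$ and have uniformly bounded derivatives. We fix $R\geq R_*$ so large that they all satisfy $\|u(s)\|<\frac12e^{-M}R$, and we set $\eta=R^{-a-1}$. We write $\Lambda=2(Nl-pj)$.

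\begin{proposition}\label{prop:floer}
For all large $l$, the groups $\tilde H_*(Q)$, $\tilde H_*(Q')$ and $\tilde H_*(\bQ)$ are isomorphic, respectively, to the homology of the source, of the target, and of the mapping cone of the continuation map
\[ CF^{\Lambda-*}(H_0)\to CF^{\Lambda-*}(H_1). \]
\end{proposition}

\begin{proof}
We show that $\mathbf Y$ satisfies the hypotheses of Theorem~\ref{thm:conley} on $\bB$, and that its Morse complex is the mapping cone. The statements about $Q$ and $Q'$ follow by restricting the argument to $\lambda=0$ and $\lambda=1$.

\emph{Step 1: the untruncated equation.} Let $(\lambda,u)$ be a solution of
\[ \partial_su=Du+W_\lambda(u),\qquad\partial_s\lambda=\lambda(1-\lambda) \]
which satisfies the inequalities defining $\bB$ for all $s\in\R$. By elliptic regularity, $u$ is smooth with bounded derivatives. The function $w=f(u)$ is a bounded solution of $\partial_sw=(D-r)w$, and $r\notin\Z$. Hence $w=0$. Thus $(\lambda,u)$ solves \eqref{eq:cont}. Its action is bounded, so its energy is finite. Conversely, our choice of $R$ ensures that every finite-energy solution of \eqref{eq:cont} satisfies the inequalities strictly.

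Let $\mathcal S$ be the set of these solutions. Its rest points are the pairs $(0,x)$ and $(1,y)$, where $x$ and $y$ are orbits of $H_0$ and $H_1$. We assign them the indices $\Lambda-|x|+1$ and $\Lambda-|y|$, where $|\cdot|$ is the degree in Floer cohomology. By regularity, the index strictly decreases along every non-constant element of $\mathcal S$. There are finitely many elements, up to translation, along which it decreases by one. We call them \emph{rigid}. They define the differential of the mapping cone.

\emph{Step 2: linearization.} Along an element of $\mathcal S$, consider the operator
\[ \bD=\partial_s-D-dW_\lambda(u) \]
on $\C^N$-valued functions. It preserves sections of $u^*TU$, on which it is the linearized Floer operator $\bD^U$. Differentiating \eqref{eq:adapted} shows that the operator induced on the quotient $\C^N/u^*TU$, trivialized by $df$, is $\partial_s-D+r$. This operator is invertible. So $\bD$ is surjective, its kernel is $\ker\bD^U$, and its limits at $s=\pm\infty$ are hyperbolic.

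\emph{Step 3: persistence.} Let $\mathcal X$ be the Banach space of bounded continuous maps $\R\to H^\nu$. Let $\cG$ be the inverse of $\partial_s-D-\frac12$ on $\mathcal X$. On the $k$-th mode it is, up to sign, convolution with $e^{(k+1/2)s}$ over the half-line where this function decays. Therefore
\begin{equation}\label{eq:tail}
\|\cG(1-\Pi_l)\|=O(1/l).
\end{equation}
Put $\tilde W_\lambda=W_\lambda-\frac12x$. For a given $\lambda(s)$, the bounded orbits of $\mathbf Y$ are the zeros of
\[ \mathcal F_l(u)=u-\cG\,\Pi_l\tilde W_\lambda(u). \]
The untruncated equation is $\mathcal F_\infty(u)=0$, where $\Pi_\infty=1$. By \eqref{eq:tail}, $\mathcal F_l\to\mathcal F_\infty$ in $C^1$ on bounded subsets of $\mathcal X$.

At an element of $\mathcal S$, the derivative $d\mathcal F_\infty$ is surjective with kernel $\ker\bD$. Indeed, hyperbolicity implies that bounded solutions of $\bD\xi=0$ decay exponentially. It also allows us to solve the inhomogeneous equation with bounded right-hand side near $s=\pm\infty$, and the compactly supported remainder is handled by Step~2.

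We apply the implicit function theorem at the rest points and at the rigid solutions. Each has a neighborhood in $\mathcal X$, of size independent of $l$, which for large $l$ contains exactly one orbit of $\mathbf Y$ up to translation. The derivative of $\mathcal F_l$ at this orbit is surjective. Near a rest point the orbit is constant, by uniqueness, and so it is a hyperbolic rest point of $\mathbf Y$. Any half-orbit which stays in a small ball around this rest point converges to it, since its limit set consists of entire orbits in that ball. Near a rigid solution we therefore obtain a transverse orbit connecting the corresponding rest points.

\emph{Step 4: compactness.} Consider entire orbits of $\mathbf Y$ in $\bB$ for a sequence $l\to\infty$. By \eqref{eq:tail}, their components with modes $|k|\geq k_0$ are $O(1/k_0)$ in $\mathcal X$, uniformly in $l$. Each individual mode is uniformly Lipschitz in $s$. So every sequence of translates has a subsequence which converges in $H^\nu$, locally uniformly in $s$, to an element of $\mathcal S$.

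Choose small balls around the rest points of $\mathcal S$. Translate the orbits successively to the times at which they leave or enter these balls. After passing to a subsequence, we obtain a chain of non-constant elements of $\mathcal S$ with matching ends. The chain is finite because the index drops at each step. Outside the corresponding finitely many time intervals of bounded length, the orbits stay in the balls. By Step~3, they converge at $\pm\infty$ to the rest points of $\mathbf Y$ near the two ends of the chain.

If the chain is empty, the orbits are rest points. Otherwise the index drops. If it drops by one, the chain consists of a single rigid solution. The orbits are then uniformly close to it, so they are those found in Step~3. Thus, for large $l$, the rest points and rigid orbits of $\mathbf Y$ correspond bijectively to those of $\mathcal S$, and every other entire orbit in $\bB$ lowers the index by at least two.

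\emph{Step 5: gradings and signs.} Consider all operators $\partial_s-D-A(s,\theta)$ on the trivial bundle $\C^N$, where $A$ is real linear and has limits in a given finite set of hyperbolic operators. For large $l$, the linear homotopy from $\Pi_l$ to $1$ in Step~3 passes through Fredholm operators. It identifies the index and the determinant line of such an operator with those of its truncation.

An orbit has degree $0$ when, in a trivialization of $TU$ compatible with $TU\oplus\C^p\cong\C^N$, its asymptotic operator has zero spectral flow to $D+\frac12$. By Step~2, the corresponding ambient operator is $D+\operatorname{diag}(\frac12I_n,-rI_p)$. The unstable space of its truncation has dimension $2nl+2p(l-j)=\Lambda$. Hence the indices of Step~1 are the dimensions of the unstable manifolds of $\mathbf Y$.

Finally, $\bD$ deforms through operators with hyperbolic limits to the direct sum of $\bD^U$ and an invertible complex linear operator. So the signs in the Floer complexes come from a coherent orientation \cite{FH} of the above class of operators, namely the one defined by capping off with planes. The signs in the Morse complex come from another one, defined by orienting the unstable spaces of the truncations. The operators with given limits form a convex set. The two orientations therefore differ by a sign $\varepsilon(x,y)$ which depends only on the limits, and gluing gives $\varepsilon(x,y)\varepsilon(y,z)=\varepsilon(x,z)$. Such a discrepancy is removed by changing the signs of generators.
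\end{proof}

\section{Algebraic loops and the Conley index}\label{sec:algebraic}

We now identify $E_l$ with a space of Laurent polynomials by setting $u(\theta)=\gamma(e^{i\theta})$. Then $Z=Z(m,j,l)$ and $Z'=Z(m',j,l)$ are closed subsets of $E_l$. The set $Z\cap(B\setminus L)$ is closed in $B\setminus L$ and open in $Z$. Restriction followed by extension by zero therefore defines a map $\Theta:\tilde H^*(Q)\to H^*_c(Z)$. In the same way, we obtain $\Theta':\tilde H^*(Q')\to H^*_c(Z')$.

\begin{proposition}\label{prop:algebraic}
For all large $l$, the maps $\Theta$ and $\Theta'$ are isomorphisms. They identify the map induced by the collapse $Q\to Q'$ with the restriction $H^*_c(Z')\to H^*_c(Z)$.
\end{proposition}

It will be convenient to have a notation for maps of this kind. Consider pairs $\mathsf A=(O,C)$ of subsets of $E_l$ with $O$ open, $C$ closed and $C\supset Z$. Put $\mathsf H(\mathsf A)=H^*_c(O\cap C)$. Write
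\[ (O,C)\prec(O',C')\qquad\text{if}\qquad O\cap C'\subset O'\cap C . \]
In this case $O\cap C'$ is closed in $O\cap C$ and open in $O'\cap C'$, so there is a map $\mathsf H(O,C)\to\mathsf H(O',C')$. Since restriction commutes with extension by zero, we have the following rule:
\begin{equation}\label{eq:rule}
\text{the maps for }(O,C)\prec(O',C')\prec(O'',C'')\text{ compose to the direct map if }O\cap C''\subset C'.
\end{equation}
Every pair satisfies $\mathsf A\prec(E_l,Z)$. By \eqref{eq:rule}, the resulting maps $\mathsf H(\mathsf A)\to H^*_c(Z)$ commute with all the others.

\begin{proof}[Proof of Proposition~\ref{prop:algebraic}]
The variety $Z$ misses the $u^0$-face, so $Z\cap(B\setminus L)=Z\cap(B\setminus L')$. Both composites $\tilde H^*(Q')\to H_c^*(Z)$ are given by restricting to this set and extending by zero. This proves the compatibility.

We prove that $\Theta$ is an isomorphism; for $\Theta'$, replace $(m,c)$ by $(m',c')$ throughout. Write $\gamma=\gamma^<+\gamma^\geq$ according to the ranges $k<-m$ and $k\geq-m$. For $0<\varrho\leq1$, let $|w|_\varrho$ be the $H^\nu$-norm of $w(\varrho e^{i\theta})$. Let $|\gamma|_\varrho$ be the maximum of the $H^\nu$-norms of the three parts $u^-,u^0,u^+$ of $u=\gamma(\varrho e^{i\theta})$. For $\varrho'\leq\varrho$ and $\vartheta=\varrho'/\varrho$, we have
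\begin{equation}\label{eq:scale}
|\gamma^\geq|_{\varrho'}\leq\vartheta^{-m}|\gamma^\geq|_\varrho,\quad
|w^+|_{\varrho'}\leq\vartheta^{j}|w^+|_\varrho,\quad
|\gamma^<|_{\varrho}\leq\vartheta^{m+1}|\gamma^<|_{\varrho'},\quad
|w^-|_{\varrho}\leq\vartheta^{1-j}|w^-|_{\varrho'} .
\end{equation}

\emph{Step 1: dilating the block.} With $w=f(\gamma)$, define $\mathsf A_\varrho=(O_\varrho,C_\varrho)$ by
\[ O_\varrho=\{|\gamma^\geq|_\varrho<R\varrho^{-c},\ |w^+|_\varrho<\eta\varrho^r\},\qquad
C_\varrho=\{|\gamma^<|_\varrho\leq R\varrho^{-c},\ |w^-|_\varrho\leq\eta\varrho^r\}. \]
By \eqref{eq:scale}, the set $O_\varrho$ grows and the set $C_\varrho$ shrinks as $\varrho$ decreases. Hence $\mathsf A_1\prec\mathsf A_\varrho$. The dilation $\gamma(t)\mapsto\gamma(\varrho t)$ identifies the one-point compactification of $O_\varrho\cap C_\varrho$ with the quotient $Q_\varrho$ of the block $B(R\varrho^{-c},\eta\varrho^r,1)$ of type $m$. In particular, $\Theta$ is the map $\mathsf H(\mathsf A_1)\to H^*_c(Z)$.

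We claim that for each fixed $\varrho_1\in(0,1)$, the map
\begin{equation}\label{eq:transport}
\mathsf H(\mathsf A_1)\to\mathsf H(\mathsf A_{\varrho_1})
\end{equation}
is an isomorphism for all large $l$. By \eqref{eq:r}, we have $\eta\varrho^r\leq(R\varrho^{-c})^{-a-1}$. So Proposition~\ref{prop:admissible} and Lemma~\ref{lem:family} apply to the family of blocks over $I=[\varrho_1,1]$. Both $Q_{\varrho_1}$ and $Q_1$ therefore include into the total quotient $Q_I$ by homotopy equivalences.

For $\varrho\in I$, let $\phi_\varrho:Q_{\varrho_1}\to Q_\varrho$ send $\gamma\in O_{\varrho_1}\cap C_{\varrho_1}$ to itself if $\gamma\in O_\varrho$, and to the base point otherwise. These maps form a homotopy in $Q_I$ from the inclusion of $Q_{\varrho_1}$ to $\phi_1$. Hence $\phi_1$ is a homotopy equivalence. It induces \eqref{eq:transport}, which proves the claim.

\emph{Step 2: a model which is independent of $l$.} Write $\gamma^\geq=\gamma^\flat+\gamma^\sharp$, where $\gamma^\flat$ has modes $-m\leq k<j+dm$. Then $F(\gamma^\flat):=f(\gamma^\geq)^-$ depends only on $\gamma^\flat$. It is a polynomial map between finite-dimensional spaces which do not depend on $l$, and $Z=\{\gamma^<=0,\ F(\gamma^\flat)=0\}$. For $T,\zeta>0$, define $\mathsf M=(\bar O,\bar C)$ by
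\[ \bar O=\{\|\gamma^\flat\|<T,\ \|\gamma^\sharp\|<T\},\qquad\bar C=\{\|\gamma^<\|\leq\zeta,\ \|F(\gamma^\flat)\|\leq\zeta\}. \]
The set $\bar O\cap\bar C$ is the product of a closed ball, an open ball and $\{\|\gamma^\flat\|<T,\ \|F\|\leq\zeta\}$.

We now use semialgebraic triviality \cite{BCR}. If $T$ is large and $\zeta$ is small depending on $T$, then each of the sets
\[ \{F=0,\ \|\gamma^\flat\|\geq T\}\qquad\text{and}\qquad\{\|\gamma^\flat\|<T,\ 0<\|F\|\leq\zeta\} \]
is homeomorphic to a product with a half-open interval. So their compactly supported cohomology vanishes. By the K\"unneth formula, $\mathsf H(\mathsf M)\to H^*_c(Z)$ is then an isomorphism \emph{for every} $l\geq j+dm$.

\emph{Step 3: interleaving.} All constants in this step are independent of $l$. Choose $T$ as in Step~2 and so large that $O_1\subset\bar O$. If $\gamma\in\bar O$ and $\|\gamma^<\|\leq1$, then, since $H^\nu$ is an algebra,
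\begin{equation}\label{eq:lip}
\|f(\gamma)\|\leq C_T,\qquad\|f(\gamma)^--F(\gamma^\flat)\|\leq C_T\|\gamma^<\| .
\end{equation}
We may therefore choose $\zeta$ as in Step~2 and so small that $\bar O\cap\bar C\subset C_1$. Then $\mathsf A_1\prec\mathsf M$.

Now let $\gamma\in\bar O\cap C_\varrho$ with $\varrho$ small. By \eqref{eq:scale}, we have $|\gamma^<|_1\leq R\varrho^{1/2}$ and $|w^-|_1\leq\eta\varrho^{1/2}$. By \eqref{eq:lip}, it follows that $\gamma\in\bar C$. Moreover, \eqref{eq:scale} and \eqref{eq:lip} give
\[ |\gamma^\geq|_\varrho\leq2T\varrho^{-m}<R\varrho^{-c},\qquad|w^+|_\varrho\leq C_T\varrho^j<\eta\varrho^r . \]
Thus there is $\varrho_1>0$, independent of $l$, such that $\bar O\cap C_{\varrho_1}\subset O_{\varrho_1}\cap\bar C$. In other words, $\mathsf M\prec\mathsf A_{\varrho_1}$. We also obtain $O_1\cap C_{\varrho_1}\subset\bar C$.

\emph{Step 4: conclusion.} Consider the maps
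\[ \mathsf H(\mathsf A_1)\to\mathsf H(\mathsf M)\to\mathsf H(\mathsf A_{\varrho_1})\to H^*_c(Z). \]
By \eqref{eq:rule} and Step~1, the composite of the first two is an isomorphism for large $l$. By Step~2, so is the composite of the last two. Hence all three maps are isomorphisms. Their composite is $\Theta$.
\end{proof}

\section{Proof of the main theorem and applications}

By \eqref{eq:colim}, the following statement implies Theorem~\ref{thm:intro}.

\begin{theorem}\label{thm:main}
The directed systems $\{HF^*_m(U)\}_{m\geq0}$ and $\{LH^*_m(U)\}_{m\geq0}$ of graded $\kk$-vector spaces are isomorphic.
\end{theorem}

\begin{proof}
A sequence of finite-dimensional vector spaces and linear maps is a direct sum of interval modules. It is therefore determined up to isomorphism by the dimensions of its terms and the ranks of all the composite maps. So it suffices to compare these numbers in each degree, for each pair $m<m'$.

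Make the choices of Sections~\ref{sec:blocks} and~\ref{sec:floer} for this pair, and take $l$ large. By Propositions~\ref{prop:floer} and~\ref{prop:algebraic},
\[ \dim HF_m^{\Lambda-k}(U)=\dim\tilde H^k(Q)=\dim H^k_c(Z)=\dim LH_m^{\Lambda-k}(U), \]
and similarly for $m'$.

Let $\varphi:A\to A'$ be a map of finite-dimensional graded vector spaces, of rank $\varphi_k$ in degree $k$. The homology of its cone has dimension
\[ (\dim A'_k-\varphi_k)+(\dim A_{k-1}-\varphi_{k-1}) \]
in degree $k$. So the ranks are determined inductively by the graded dimensions of the source, the target and the homology of the cone. By Proposition~\ref{prop:floer} and Corollary~\ref{cor:cone}, the map $HF_m^{\Lambda-k}\to HF_{m'}^{\Lambda-k}$ therefore has the same rank as $\tilde H^k(Q')\to\tilde H^k(Q)$. By Proposition~\ref{prop:algebraic}, this is the rank of the restriction $H^k_c(Z')\to H^k_c(Z)$, which is dual to $LH_m^{\Lambda-k}\to LH_{m'}^{\Lambda-k}$.
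\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:galois}]
Both sides of Theorem~\ref{thm:main} commute with extension of the coefficient field. So it suffices to compare dimensions and ranks over $\mathbb F_\ell$ and $\Q_\ell$, for all primes $\ell$. The varieties $Z(m,j,l)$ associated to $U^\sigma$, and the embeddings between them, are the conjugates by $\sigma$ of those associated to $U$. The two diagrams are thus isomorphic as diagrams of schemes, and they have isomorphic compactly supported \'etale cohomology. By Artin's comparison theorem \cite{SGA}, the systems $LH^*_m(U)$ and $LH^*_m(U^\sigma)$ have the same dimensions and ranks. Now apply Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:vanishing}]
The ring $SH^*(U)$ vanishes if and only if its unit does. By Section~\ref{sub:SH}, this means that the one-dimensional space $HF^0_0(U)=H^0(U)$ maps to zero in some $HF^0_m(U)$. By Theorem~\ref{thm:main}, this is equivalent to the vanishing of $LH^0_0(U)\to LH^0_m(U)$. Finally, $LH^0_0(U)$ is spanned by the fundamental class of the smooth connected variety $Z(0,j,l)$.
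\end{proof}

\end{document}
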